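\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\Ann}{\mathsf{Ann}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}

\title{The bullet problem:\\ reading the space-time diagram along a bullet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A gun fires one bullet per second. The speeds are independent and uniform on $[0,1]$, and bullets that meet annihilate. We prove the conjecture that the critical speed lies strictly between $0$ and $1$: a fast first bullet survives with positive probability, and a slow one is almost surely destroyed. The proof embeds the space-time diagram in that of a coalescing model. Read along the line of a test bullet, this second diagram has a density of product form.
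\end{abstract}

\section{Introduction}

A gun fires a bullet every second, always in the same direction. The speeds are independent and uniform on $[0,1]$, and two bullets that meet destroy each other. Can the first bullet fly forever? The model is due to Wilson~\cite{KW14}. The \emph{bullet problem} is to show that there is a critical speed $s_c\in(0,1)$ above which the first bullet may survive and below which it cannot. It is stated in~\cite{DKJ19}, and in~\cite{ST17} for Poisson firing times.

The analogous transition is known when the speeds are uniform on a finite set~\cite{DKJ19}, and the symmetric three-speed ballistic annihilation model is solved in~\cite{HST21}. For atomless speeds, Broutin and Marckert~\cite{BM20} found the law of the number of survivors among $n$ bullets, but this law does not decide the fate of the first one. Meisel~\cite{Mei25} gave a pathwise characterisation of $s_c$. To our knowledge, neither $s_c<1$ nor $s_c>0$ was known for uniform speeds on $[0,1]$.

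\medskip
We prove both inequalities, see Theorem~\ref{thm:main}. We do not compute $s_c$, and we do not decide what happens at $s_c$.

A related idea appears in the work of Casse~\cite{Cas24}. He writes the density of the space-time diagram of a two-speed bullet model as a product of local weights, and then reads the diagram in another direction. In this way, an annihilating model becomes a model in which one of two colliding bullets survives. His theorems do not apply to a continuum of speeds, but our proof has a similar feature. We pass to a coalescing model and read its diagram along the line of a test bullet. The clusters that cross this line have a product density, which we compare with a supermartingale.

Some ingredients are borrowed. The exchange of time and distance is in~\cite{ST17,DKJ19}. The independence of the two sides of an untouched line is used by Piasecki~\cite{Pia95}. The parity relation between annihilation and coalescence is classical for random walks~\cite{Arr81}, and a two-speed ballistic model with both reactions is studied in~\cite{BEK00}. The ergodic argument at the end of Section~\ref{sec:appli} is adapted from~\cite{DKJ19}.

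\paragraph{Content:}
Section~\ref{sec:def} contains the main result, the estimate behind it, and the coalescing model. In Section~\ref{sec:lin}, we introduce lineages, state Theorems~\ref{thm:cover} and~\ref{thm:lin} about them, and deduce the main result. Section~\ref{sec:heu} gives a heuristic. Theorems~\ref{thm:cover} and~\ref{thm:lin} are proved in Section~\ref{sec:proof}.

\section{Definitions and presentation of the results}\label{sec:def}

Ties, such as triple collisions at positive times, have probability zero and are ignored. Unless stated otherwise, $C$ is an absolute constant and $C_\varepsilon$ depends only on $\varepsilon$. Their values may change from line to line.

\subsection{The bullet process}

Bullet $i\geq0$ leaves the origin at time $i$ with speed $s_i$. Let $\vartheta(s)$ be the probability that bullet $0$ is never destroyed, given $s_0=s$. This happens if and only if the process made of the bullets $1,2,\dots$ never touches the line of bullet $0$. So $\vartheta$ is nondecreasing. Put $s_c=\inf\{s:\vartheta(s)>0\}$.

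\begin{theorem}\label{thm:main}
We have $0<s_c<1$. Moreover, there is $\beta>0$ such that, for $s$ close enough to $1$ and all $r\geq1$, a first bullet of speed $s$ is destroyed by a bullet of index at least $r$ with probability at most $C(1-s)r^{-\beta}$.
\end{theorem}

\subsection{The diagram seen from a test bullet}

Fix $a\in(0,1/2]$. We treat two cases together:
\[
\text{the \emph{fast case}: }\alpha=1-a,\ \sigma=1;\qquad\text{the \emph{slow case}: }\alpha=a,\ \sigma=-1.
\]
Use the coordinates $t=\text{distance}/\alpha$ and $\xi=\sigma(\text{time}-t)$, and from now on call $t$ the time. The bullets become annihilating particles that start from the integers with velocities $v=\sigma(\alpha/s-1)$. A bullet of speed $\alpha$ stands still. The law $\nu$ of the velocities has density $f(v)=\alpha/(1+\sigma v)^2$, on $(-a,\infty)$ in the fast case and on $(-\infty,1-a)$ in the slow case. Hence $\nu(-\infty,0)=a$. We write $F(u)=\nu(0,u)$, so that
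\[
F(u)=\frac{\alpha u}{1+\sigma u}\leq u\qquad\text{for $u>0$ in the support of $\nu$.}
\]

Let the particles started from $-1,\dots,-(r-1)$ evolve alone. We denote by
\begin{itemize}
\item $V^a_r$ the probability that they all annihilate without reaching $0$,
\item $T_r(c,v)$, for $v<c$, the probability that they all annihilate inside the triangle bounded by the lines $\xi=-r+ct$ and $\xi=vt$.
\end{itemize}
Both equal $1$ when $r=1$. In the fast case, $V^a_r$ is the probability that $r-1$ consecutive bullets annihilate without being caught by a test bullet of speed $1-a$ fired just after them. In the slow case, they must annihilate without catching a test bullet of speed $a$ fired just before them. So $V^a_r$ is nondecreasing in $a$. The triangle grows when the interval $[v,c]$ shrinks, and
\begin{equation}\label{eq:TV}
T_r(c,v)\leq V_r^b\qquad\text{if }\nu(-\infty,v)\leq b\leq 1/2.
\end{equation}

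We often use the following \emph{first touch} remark. Take a line issued from $0$, and particles on one side of it. If the $r$-th particle is the first to touch the line, then the $r-1$ particles before it annihilate each other inside the triangle formed by the two lines.

Theorem~\ref{thm:main} follows quickly from the next estimate.

\begin{theorem}\label{thm:V}
In both cases, there are $a_0,\beta>0$ such that $\sum_r r^\beta V_r^{a_0}<\infty$.
\end{theorem}

We write $\|V^a\|_{\beta,R}=\sum_{r\leq R}r^\beta V^a_r$.

\subsection{A coalescing bullet model}

A \emph{letter} is a pair $(\chi,v)$ made of a colour $\chi\in\{0,1\}$ and a velocity. It is \emph{real} if $\chi=1$, and a \emph{ghost} otherwise. A \emph{word} $w$ is a finite sequence of letters. It is even or odd according to its number of real letters. We give each letter the law $\frac12(\delta_0+\delta_1)\otimes\nu$, and we let $\mu$ be the sum over all lengths of the product measures on words.

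Letter $i$ starts from the site $-(\chi_2+\dots+\chi_i)$. Thus the real letters occupy consecutive integers. We denote by $\Ann(w)$ their annihilating system, and by $\ell(w)$ the distance between the first and the last letter.

In the coalescing model, every letter is a particle. Two particles that meet merge, and their colours add modulo $2$. \emph{The new particle follows the left one if the left one has colour $1$, and the right one otherwise.} Letters that share a site interact at time $0$. All of them but the first are ghosts, and such a ghost is absorbed at once unless it is slower than all earlier letters of that site.

Each particle moves on the line of one of its letters, called its \emph{root}. The particle containing letter $1$ is the \emph{front}, and $X(t)$ is its position. The rule has three immediate consequences.
\begin{enumerate}
\item[(P1)] The particles of colour $1$ form $\Ann(w)$. The trajectories do not depend on $\chi_1$.
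\item[(P2)] The function $X$ is convex, and the trajectory of the leftmost particle is concave.
\item[(P3)] As long as letter $i$ is a root, the letters up to $i$ move as if the later ones were absent, and the later ones move as in the word that starts with $i$. Letter $i$ stops being a root when it loses a collision on its right, or when the annihilating system of the later letters touches its line.
\end{enumerate}

For $y>0$, let $\tau_y(w)$ be the time at which $X$ reaches $y$. If it is finite, the letters of the front at that time form a prefix, the \emph{$y$-cluster of $w$}. A word equal to its own $y$-cluster is called a \emph{$y$-cluster}.

Let $1=i_1<i_2<\dots$ be the successive roots of the front. Let $r_k$ be the distance between the sites of $i_k$ and $i_{k+1}$, with $r_k=\infty$ if $i_k$ is the last root. By (P3), $i_{k+1}$ is real, and the $r_k-1$ real letters between $i_k$ and $i_{k+1}$ annihilate each other in the triangle formed by their lines. We say that $w$ is \emph{$y$-short} if
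\begin{equation}\label{eq:short}
r_k\leq y+r_1+\dots+r_{k-1}\qquad\text{for every $k$ such that }v_{i_k}<0.
\end{equation}
This holds in particular when $v_1>0$. A $y$-short word has a $y$-cluster, which is $y$-short too.

\section{Lineages}\label{sec:lin}

\subsection{Definition and two estimates}

Fix integers $y_0,R\geq1$ and $\kappa\in(0,1)$, and put $t_0=0$. A \emph{lineage} is a possibly empty sequence of \emph{steps} $(d_j,K_j)_{1\leq j\leq k}$, where $d_j\geq0$ is an integer and $K_j$ is a word, with the following properties. Define the \emph{offsets} $y_j=2^{d_j}y_{j-1}+\ell(K_j)+1$. Then
\begin{enumerate}
\item for $y=2^{d_j}y_{j-1}$, the word $K_j$ is a $y$-short $y$-cluster with $\ell(K_j)<R$; we put $t_j=\tau_y(K_j)$;
\item $\tau_{y_{j-1}}(K_j)>t_{j-1}$.
\end{enumerate}
The weight of a lineage is
\[
\prod_j\kappa^{\,d_j+\mathbf 1\{K_j\text{ odd}\}}\,\mu(\di K_j).
\]
For $N$ a power of $2$, let $\Omega(N)$ be the total weight of the lineages whose final offset lies in $(N/2,N]$.

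The first estimate says that lineages control $V^a$.

\begin{theorem}\label{thm:cover}
Given $y_0$ and $\kappa$, there is a constant $C'$ with the following property. Let $\beta\in[0,1]$ and
\[
S=\sum_N\Omega(N)\,N^\beta\min(1,R/N)^2.
\]
If $a\|V^a\|_{\beta,R-1}\leq1/4$ and $aS\leq1/C'$, then $\|V^a\|_{\beta,R}\leq C'S$.
\end{theorem}

The second one bounds the weight of lineages.

\begin{theorem}\label{thm:lin}
There is $\eta\in(0,1)$ such that, for every $\varepsilon\in(0,\eta/100]$, one can choose $y_0$, $\kappa$ and $C_\varepsilon\geq1$ with the following properties. Assume that $a\|V^a\|_{0,R}\leq1/C_\varepsilon$.
\begin{enumerate}
\item[(i)] For all $N$, we have $\Omega(N)\leq C_\varepsilon N^{2\varepsilon}$.
\item[(ii)] Suppose that $\varepsilon=\eta/100$, $a<b\leq1/2$, $L\geq1$ and $b\|V^b\|_{0,2L}\leq1/C_\varepsilon$. Then, for all $N$,
\[
\Omega(N)\leq(b-a)^{-C_\varepsilon}N^{2\varepsilon}\min(N,L)^{-\eta}.
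\]
\end{enumerate}
\end{theorem}

In the fast case, the proof of Theorem~\ref{thm:lin} uses Theorem~\ref{thm:V} for the slow case. So the whole argument is run twice, the slow case first.

\subsection{Application to the bullet problem}\label{sec:appli}

\begin{proof}[Proof of Theorem~\ref{thm:V}]
Let $C_0$ be the constant of Theorem~\ref{thm:lin} for $\varepsilon=\eta/100$, and let $\varepsilon_1=\eta/(100C_0^2)$. For a large integer $L_0$, put
\[
b_0=L_0^{-3\varepsilon_1},\qquad b_j=b_0^{2C_0}(1+2^{-j}),\qquad L_j=L_0^{2^j}\qquad(j\geq1).
\]
Below, the constants do not depend on $L_0$ or $j$. In the inductions on $R$, we use $\|V^a\|_{0,R}\leq\|V^a\|_{\beta,R-1}+1$.

First take $a=b_0$, $\varepsilon=\varepsilon_1$ and $\beta=0$. For $R\leq2L_0$, Theorem~\ref{thm:lin}(i) gives $S\leq CL_0^{2\varepsilon_1}$ whenever it applies, and $b_0L_0^{2\varepsilon_1}$ is small. By Theorem~\ref{thm:cover} and induction on $R$, we get $b_0\|V^{b_0}\|_{0,2L_0}\leq CL_0^{-\varepsilon_1}$. So Theorem~\ref{thm:lin}(ii) can be used with $(b,L)=(b_0,L_0)$.

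Now take $\varepsilon=\eta/100$ and $\beta=\eta/4$. We claim that
\begin{equation}\label{eq:ind}
\|V^{b_j}\|_{\beta,2L_j}\leq Cb_0^{-C_0}\qquad\text{for all }j\geq1.
\end{equation}
Since $b_jb_0^{-C_0}\leq2b_0^{C_0}$ is small, this bound allows the use of (ii) with $(b,L)=(b_j,L_j)$.

Suppose that~\eqref{eq:ind} holds below $j$, and let $a=b_j$ and $R\leq2L_j$. If $a\|V^a\|_{0,R}\leq1/C_0$, then (ii) gives, for every $i<j$,
\[
\Omega(N)N^\beta\leq(b_i-b_j)^{-C_0}\min(N,L_{i+1})^{-\eta/5}\max(1,N/L_{i+1}).
\]
We use $i=0$ for $N\leq L_1$, the index $i$ for $L_i<N\leq L_{i+1}$ when $1\leq i<j$, and $i=j-1$ for $N>L_j$. For $i\geq1$, we have $(b_i-b_j)^{-C_0}\leq2^{(i+1)C_0}L_0^{\eta/10}$. Hence
\[
S\leq Cb_0^{-C_0}+C\sum_{i\geq1}2^{(i+1)C_0}L_0^{\eta/10}L_i^{-\eta/5}\leq Cb_0^{-C_0}.
\]
Theorem~\ref{thm:cover} and induction on $R$ give~\eqref{eq:ind} for $j$. By monotonicity in $a$, the value $a_0=b_0^{2C_0}$ is suitable.
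\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put a particle of velocity $0$ at site $0$. Say that particle $r\geq1$ \emph{threatens} it if particle $r$ has negative velocity and the particles in between, evolving alone, annihilate in the triangle formed by the two lines. By~\eqref{eq:TV}, this has probability
\begin{equation}\label{eq:threat}
\int_{v<0}T_r(0,v)\,\nu(\di v)\leq aV_r^{a_0}\qquad(a\leq a_0).
\end{equation}
In the fast case, bullet $r$ can destroy bullet $0$ only if it threatens it. Summing~\eqref{eq:threat} gives the stated tail bound. In particular $\vartheta(s)\geq1-C(1-s)$ near $1$, so $s_c<1$.

In the slow case, the positive sites carry the earlier bullets. Decrease $a_0$ so that $a_0\sum_rV^{a_0}_r\leq1/2$, and suppose that $\vartheta(s)>0$ for some $s<a_0$. In an i.i.d.\ sequence of speeds indexed by $\mathbb Z$, consider the event that $s_n\in(s,a_0)$, that no earlier bullet threatens bullet $n$, and that the process of the later bullets never touches its line. By independence, it has probability at least $(a_0-s)\vartheta(s)/2$. By the ergodic theorem, it occurs almost surely for some $n\geq1$. Then bullet $n$ is never destroyed in the process of the bullets $1,2,\dots$, so it touches the line of speed $s$ issued from time $0$. This gives $\vartheta(s)=0$, a contradiction. Hence $s_c\geq a_0$.
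\end{proof}

\section{Heuristic}\label{sec:heu}

This section is not used in the proofs. Pretend that all velocities are positive and that $f$ is constant. Cut a word into the clusters that successively cross a vertical line. If no real particle reaches the line, all these clusters are even. By (P1), each one is even with probability $1/2$.

Let $H(y,t)=\PP(\tau_y>t)$. After a crossing at time $t$ that leaves the offset $y$, the next crossing time $t'$ is such that $H(y,t')/H(y,t)$ is uniform on $[0,1]$. The key inequality, Lemma~\ref{lem:mono}, says that $H(y,t)/y$ is nondecreasing in $y$. So each step multiplies $H/y$ by at least a uniform variable. Since $\int_0^1x^{-1/2}\di x=2$, the quantity $2^{-k}(y_k/H(y_k,t_k))^{1/2}$ is a supermartingale. With about $N$ particles, $H/y$ ends near $N^{-2}$, which suggests that $V_N$ is at most of order $1/N$. This corresponds to Theorem~\ref{thm:lin}(i), and it just fails to be summable.

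To gain a power of $N$, we need $H/y$ to increase strictly when the offset makes a large jump. A large jump without increase contains a large triangle. If such triangles are rare, so are these jumps. If they are frequent, they force $H/y$ to increase at all later scales. So only a few scales give no gain, and this is Theorem~\ref{thm:lin}(ii).

\section{Proofs of Theorems~\ref{thm:cover} and~\ref{thm:lin}}\label{sec:proof}

\subsection{Construction of the density of a cluster}

Let $K$ be a $y$-cluster, and put $\ell=\ell(K)$, $t'=\tau_y(K)$ and $y'=y+\ell+1$. Let $w'$ be a nonempty word with first colour $\chi'$. When $K$ and $w'$ evolve separately, the gap between them is concave in time by (P2). So they have not met by time $t'$ if and only if this gap is positive at time $t'$. In other words,
\begin{equation}\label{eq:cut}
K\text{ is the $y$-cluster of }Kw'\iff\tau_{y+\ell+\chi'}(w')>t'.
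\end{equation}

Fix $N\geq2$ and put $z=1-1/N$. In an i.i.d.\ sequence of letters, mark each real letter independently with probability $1/N$, and erase everything from the first marked letter on. We call the result a \emph{tail}. It has at least $r$ real letters with probability $z^r$. The \emph{random word} is a ghost with velocity of law $\nu$, followed by a tail. Any of its letters is followed by an independent tail. Put
\begin{gather*}
H(y,t)=\PP(\tau_y>t),\qquad H^*=1-z+zH,\qquad \bar H(y,t)=\tfrac12\big(H(y-1,t)+H^*(y,t)\big),\\
h(u,t)=\PP(v_1>0,\ X(t)<ut),\qquad \varphi(u,t)=h(u,t)/F(u).
\end{gather*}
Let $\theta(u,t)$ be the probability that the annihilating system of the tail has not touched the line of velocity $u$ issued from $0$ by time $t$. It is nondecreasing in $u$ and nonincreasing in $t$.

\begin{lemma}\label{lem:dens}
On the $y$-clusters $K$ that start with a ghost, the $y$-cluster of the random word has law $2z^\ell\bar H(y',t')\,\mu(\di K)$.
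\end{lemma}

\begin{proof}
The random word starts with $K$ with probability $2z^\ell\mu(\di K)$. Next comes a ghost, a real letter or nothing, with probabilities $1/2$, $z/2$ and $(1-z)/2$. Apply~\eqref{eq:cut}.
\end{proof}

\begin{lemma}\label{lem:mono}
Let $A(x,t)=\sum_{r\geq1}z^rf(x+r/t)\int_0^xT_r(x+r/t,v)\,\nu(\di v)$. For $0<u\leq u'$ and $0<t\leq s$,
\begin{gather}
\int_0^u\theta(v,t)\,\nu(\di v)\leq h(u,t)\leq F(u)\,\theta(u,t),\label{eq:key}\\
\log\frac{\varphi(u',t)}{\varphi(u,t)}\geq\int_u^{u'}\frac{A(x,t)}{F(x)}\,\di x\geq0,\label{eq:gain}\\
h(y/s,s)\leq2\max(1,y/t)\,\frac ts\,h(y/t,t).\label{eq:decay}
\end{gather}
\end{lemma}

\begin{proof}
If the annihilating system of the tail has not touched the line of letter $1$, then $X(t)=v_1t$ by (P3). This gives the lower bound in~\eqref{eq:key}. If $X(t)<ut$, then, by convexity, $v_1<u$ and the front has stayed to the left of the line of velocity $u$. By (P1), so has the annihilating system of the tail. This last event is independent of $v_1$, which gives the upper bound.

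Suppose next that $v_1=v\in(0,x)$ and that the $r$-th real letter has velocity $c=x+r/t$. Suppose also that the real letters in between annihilate in the triangle, and that the later ones do not touch the line of this $r$-th letter by time $t$. Then the front changes its root exactly once before time $t$, and $X(t)=xt$. These events are disjoint for different $r$, and $\theta(c,t)\geq\theta(x,t)$. So, for almost every $x$,
\[
\partial_xh(x,t)\geq\big(f(x)+A(x,t)\big)\theta(x,t)\geq\big(f(x)+A(x,t)\big)\frac{h(x,t)}{F(x)}.
\]
As $h(\cdot,t)$ is nondecreasing, integration gives~\eqref{eq:gain}.

Finally, $h(u,t)$ is nonincreasing in $t$ by convexity. So $h(y/s,s)\leq h(y/s,t)\leq\varphi(y/t,t)F(y/s)$, and~\eqref{eq:decay} follows from the formula for $F$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cover}}

For a prefix $K$ of a word $w$, call a real letter of $K$ \emph{open} if, in $\Ann(w)$, it is not annihilated with another letter of $K$. Let $\op(w,K)$ be the number of open letters. It has the parity of $K$.

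\begin{lemma}\label{lem:open}
Let $w=Kw'$ and let $K'$ be a prefix of $w'$. Then
\[
\op(w,KK')\leq\op(w,K)+\op(w',K').
\]
Suppose moreover that $K'$ is odd, that it is the cluster of $w'$ at some level, and that no letter of $K'$ reaches this level in $\Ann(w)$. Then $\op(w,KK')\leq\op(w,K)-1$.
\end{lemma}

\begin{proof}
Let $d$ be the number of letters of $K'$ annihilated with letters of $K$ in $\Ann(w)$. Each of them is the rightmost living particle of $w'$ when it dies. So, as long as a letter of $K'$ lives, the letters of $w'$ evolve as in $\Ann(w')$, modified by $d$ successive removals of the rightmost particle. We do not count removed letters as open.

One such removal changes the number of open letters of $K'$ by at most one. Indeed, afterwards, the systems with and without it differ by at most one particle, which is the rightmost. This particle is carried successively by letters $q_1<q_2<\dots$, and the two pairings differ only in the pairs $\{q_i,q_{i+1}\}$. So only the last $q_i$ in $K'$ can change status. Therefore
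\[
\op(w,KK')\leq\big(\op(w,K)-d\big)+\big(\op(w',K')+d\big).
\]

For the second claim, repeat the argument in systems where particles are deleted when they reach the level, and are then not counted as open. Without removals, $K'$ has no open letter. With the $d$ removals, its letters behave as in $\Ann(w)$. So $\op(w,KK')\leq\op(w,K)$, and parity makes this inequality strict.
\end{proof}

Let $r\leq R$. Consider the words that end with their $(r-1)$-th real letter, placed so that the real letters start from $-1,\dots,-(r-1)$. They have $\mu$-measure $1$, and those whose annihilating system dies out without reaching $0$ have measure $V_r^a$. The colours are independent of the velocities, so by Markov's inequality we lose at most a factor $2$ by requiring at most $4R$ letters. We now cut such a word into pieces.

\paragraph{The cutting procedure:}
We keep a remaining word, an offset $y$, initially $y_0$, and a stack. The \emph{level} is the site of the first remaining letter plus $y$. An entry of the stack consists of a suffix, a site called its \emph{wall}, a \emph{threshold}, and possibly a letter called its \emph{killer}. The bottom entry is the whole word, with wall $0$, threshold $\infty$ and no killer. We repeat the following until the word is exhausted.
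\begin{enumerate}
\item If the remaining word is $y$-short, cut off its $y$-cluster $K$ and replace $y$ by $y+\ell(K)+1$. Then, as long as $y$ exceeds the threshold of the top entry, remove this entry and double $y$.
\item Otherwise, let $k$ be the first index that violates~\eqref{eq:short}. Cut off the letters up to $i_k$; we call this piece an \emph{interruption}. Push the new remaining word on the stack, with wall at the site of $i_k$, killer $i_{k+1}$ and threshold $y+r_1+\dots+r_{k-1}$. If $i_k$ is the last root, there is no killer and the threshold is $\infty$. Reset $y$ to $y_0$.
\end{enumerate}

The procedure has three properties.
\begin{itemize}
\item In the annihilating system of the suffix of an entry, no letter before the killer reaches the wall. If there is no killer, no letter reaches it. This follows from (P3) and $v_{i_k}<0$.
\item The level is never to the left of the top wall. Indeed, cutting a cluster does not decrease the level. A finite threshold is the distance from the wall to the level just before the entry was pushed, and the doubling moves the level by more than this distance.
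\item An entry whose killer has been cut off does not remain on top. Indeed, the previous property then gives $y\geq r_k$, which exceeds the threshold.
\end{itemize}
If there are $j$ interruptions, then, by~\eqref{eq:cut}, the other pieces form $j+1$ lineages. They contain at most $j$ doublings in total.

\paragraph{The number of odd clusters:}
Let $w_0,\dots,w_n$ be the suffixes in the stack, and let $w_{n+1}$ be the remaining word. Put
\[
\Phi=\sum_{i=0}^n\op(w_i,\,w_i\setminus w_{i+1}).
\]
This is nonnegative, and it is zero at the start. We follow it using Lemma~\ref{lem:open}. Removing an entry or cutting an even cluster does not increase $\Phi$. An interruption increases it by at most $1$, since only its last letter can be open in the word it is cut from. An odd cluster that contains the top killer increases it by at most $1$, and there are at most $j$ of those. Every other odd cluster decreases $\Phi$. So there are at most $3j$ odd clusters.

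\paragraph{Summation:}
Give an interruption with $n$ real letters the factor $(1+n)^\beta$. It consists of $k\geq1$ roots of negative velocity, separated by triangles. By~\eqref{eq:TV}, the weighted $\mu$-measure of the interruptions is at most
\[
\sum_{k\geq1}2a\big(2a\|V^a\|_{\beta,R-1}\big)^{k-1}\leq4a.
\]
Let $N_0,\dots,N_j$ be the final offsets of the lineages, rounded up to powers of $2$. Each $N_i$ exceeds the number of real letters of its lineage. So $r^\beta$ is at most $\prod N_i^\beta$ times the factors of the interruptions. Since there are at most $4R$ letters and $j$ doublings, $\prod\max(1,N_i/R)\leq2^j(2y_0+8)^{j+1}$. The measure $\mu$ is multiplicative under concatenation, so
\[
\tfrac12\|V^a\|_{\beta,R}\leq\sum_{j\geq0}\big(16a\kappa^{-4}\big)^j\big((2y_0+8)^2S\big)^{j+1}.
\]
This proves Theorem~\ref{thm:cover}.\qed

\subsection{Proof of Theorem~\ref{thm:lin}}

Fix $N$, $R$ and $L$, with $L=1$ for part (i). Put $\gamma=1/2-\varepsilon$ and $\delta=\varepsilon/20$. We assume throughout that $y_0\geq1/\delta$ and $a\|V^a\|_{0,R}\leq10^{-4}$.

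\paragraph{A threshold velocity:}
For $t>0$, let $t^+=\min\{2^i:i\in\mathbb Z,\ 2^i\geq t\}$. Let $M(u,t)$ be the sum, over $r\leq\min(R,ut^++1)$, of $z^{r-1}$ times the following probability: the particles started from $-1,\dots,-(r-1)$ all annihilate by time $t^+$, without touching the line of velocity $u$ issued from $0$. Then $M\geq1$, and $M$ is nondecreasing in both variables. Put
\[
u_*(t)=\sup\{u\leq1/100:\ F(u)M(u,t)\leq1/500\}.
\]
This function is positive, nonincreasing, and constant on dyadic intervals. Put also $\rho(u,t)=h(u,t)/u$.

\begin{lemma}\label{lem:rho}
There is an absolute $\eta_1\in(0,1]$ with the following property. Let $4/t\leq u\leq u'$ be in the support of $\nu$, and let $\lambda=\max(u',u_*(t))/\max(u,u_*(t))$. Then
\[
\frac{\rho(u,t)}{\rho(u',t)}\leq\min\Big(\frac{1+\sigma u'}{1+\sigma u},\ C(1+u')^2\lambda^{-\eta_1}\Big).
\]
\end{lemma}

\begin{proof}
We have $\rho=\alpha\varphi/(1+\sigma u)$, so~\eqref{eq:gain} gives the first bound. If $u_*=1/100$, we are in the slow case, and the first bound implies the second. So assume that $u_*<1/100$. It suffices to show that
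\begin{equation}\label{eq:four}
\varphi(4u,t)\geq(1+1/C)\,\varphi(u,t)\qquad\text{for }\max(8u_*,4/t)\leq u\leq1/8,
\end{equation}
and to iterate this inequality.

Put $v_*=2u_*$, so that $F(v_*)M(v_*,t)>1/500$, and put $r_*=\lfloor\min(R,v_*t^++1)\rfloor$. For $k\leq r_*$, consider annihilating particles started from $1,\dots,\min(k,g)$, where $\PP(g\geq r)=z^r$. Let $\pi$ be the minimum over $k$ of the probability that they have not touched the line of velocity $2v_*$ issued from $0$ by time $t^+$. For $c\geq2u$, put
\[
\Pi(c)=\sum_{r\leq R}z^r\int_{v\leq c-2r/t}T_r(c,v)\,\nu(\di v).
\]
By the first touch remark, $\Pi(c)$ bounds, for every $k$, the probability that the line of velocity $c$ is touched by time $t/2$. A line of velocity at most $2v_*$ issued from a site $r\leq r_*$ meets it by that time. So $\Pi(c)\geq1-\pi$.

Now take $k=r_*$, and consider the following event. Particle $r$ has velocity in $(v_*,2v_*)$, the earlier particles annihilate each other by time $t^+$ without touching its line, and the later ones have not touched its line by time $t^+$. These events are disjoint, since particle $r$ is then the leftmost one at time $t^+$. So
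\[
\Pi(c)\geq z\,\nu(v_*,2v_*)\,M(v_*,t)\,\pi\geq\pi/2000.
\]
Hence $\Pi(c)\geq1/4000$. By~\eqref{eq:TV}, the velocities $v>0$ contribute at least $10^{-4}$ to it. They satisfy $r/t\leq c/2$. The change of variable $x=c-r/t$ now gives $\int_u^{4u}A(x,t)\,\di x\geq10^{-4}\nu(2u,4u)$, and~\eqref{eq:four} follows from~\eqref{eq:gain}.
\end{proof}

We take $\eta\leq\eta_1/10$ small. The only other conditions on $\eta$ appear in Lemma~\ref{lem:nonflat} and in~\eqref{eq:mainterm}, and they are absolute.

\paragraph{Jumps:}
Fix $y\geq y_0$, and consider the $y$-cluster of the random word, with $\ell$, $t'$ and $y'$ as above. We say that there is a \emph{jump} if $v_1>0$, $\ell<R$ and $y'\leq N$. Let $c$ be the velocity of the root at time $t'$, let $r$ be the distance from its site to $0$, and let $n=\ell-r$. By (P3), $n$ is even. Put
\[
u=\frac y{t'}\ \leq\ c=\frac{y+r}{t'}\ \leq\ u'=\frac{y+\ell}{t'}.
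\]
These numbers are in the support of $\nu$, as they are average velocities of trajectories. The quantities $\rho$, $\varphi$, $u_*$ and $\lambda$ are taken at time $t'$, and $\bar H$ stands for $\bar H(y',t')$. Define
\begin{gather*}
G=\max\big(H(y'-1,t'),\bar H/4\big),\qquad q=h(u,t'),\\
Q=\Big(\frac{\rho(u)u'}G\Big)^\gamma\lambda^\eta,\qquad Y=\Big(\frac yq\Big)^\gamma Q=\Big(\frac{y+\ell}G\Big)^\gamma\lambda^\eta,
\end{gather*}
with $Q=Y=0$ when there is no jump. We have $h(y/t,t)=\PP(v_1>0,\tau_y>t)$, and $\tau_y$ is finite and atomless on $\{v_1>0\}$. So, on this event, the law of $q$ is the Lebesgue measure on $(0,1-a)$.

Since $G\geq h(u',t')$, Lemma~\ref{lem:rho} gives
\begin{equation}\label{eq:Q}
Q\leq\big(\rho(u)/\rho(u')\big)^\gamma\lambda^\eta\leq C(1+u')\lambda^{-\eta_1/6}.
\end{equation}
Consequently,
\begin{equation}\label{eq:nogain}
Q>0.95\quad\Longrightarrow\quad\lambda\leq C(1+u')^C\quad\text{and}\quad\bar H\leq4G\leq5\lambda\rho(u)u'.
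\end{equation}

Let $\cG$ be generated by the letters up to the root. It determines $t'$, and $Q$ is then a function of $n$. By (P3), given $\cG$, the later letters form a tail conditioned on an event of probability $\theta(c,t')$. By~\eqref{eq:key}, $\theta(c,t')\geq\theta(u,t')\geq\varphi(u)$.

The $n$ real letters absorbed by the root annihilate each other by time $t'$. By (P2), they do so in the triangle that defines $T_{n+1}(u',c)$. Let $B_n\leq T_{n+1}(u',c)$ be the probability of this event, with $B_0=1$. The words with $n$ real letters have $\mu$-measure $2$. So the argument of Lemma~\ref{lem:dens} and~\eqref{eq:nogain} show that each value of $n$ for which $Q>0.95$ has conditional probability at most
\begin{equation}\label{eq:cond}
\frac{2z^nB_n\bar H}{\varphi(u)}\leq10\,\lambda\,u'\,\frac{F(u)}u\,z^nB_n.
\end{equation}

Call a jump \emph{flat} if $\ell\geq\delta y$, $u'\geq u_*$, $Q>0.95$ and, in the slow case, $u'\leq1/2$.

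\begin{lemma}\label{lem:nonflat}
A jump that is not flat satisfies $Q\leq1+\delta$, or else $u'<u_*$ and $Q\leq1+u'$. If $u\geq u_*/(1+\delta)$, the first alternative holds. If $u<u_*/(1+\delta)$, then $\EE[Q;\ \text{not flat}\mid\cG]\leq0.98$.
\end{lemma}

\begin{proof}
We use~\eqref{eq:Q} and Lemma~\ref{lem:rho}. If $\ell<\delta y$, then $u'\leq(1+\delta)u$ and $Q\leq1+\delta$. If $u'<u_*$, then $\lambda=1$ and $Q\leq1+u'\leq1.01$.

Consider the slow case with $u'>1/2$. If $u\geq1/4$, then $(1-u')/(1-u)\leq\lambda^{-1/3}$, so $Q\leq1$. If $u<1/4$, then $J=\rho(u)/\rho(u')$ satisfies $J\leq2/3$ and $\lambda\leq(C/J)^{1/\eta_1}$, so $Q\leq0.95$ for $\eta$ small. This proves the first claim. The second follows, because $\ell\geq\delta y$ then implies $u'\geq u_*$.

Let $u<u_*/(1+\delta)$. A jump with $u'\geq u_*$ has $\ell\geq\delta y$, so it is flat or has $Q\leq0.95$. Let $u''$ be the largest possible value of $u'$ below $u_*$, if there is one. By~\eqref{eq:cond},
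\[
\PP(u'<u_*,\ Q>0.95\mid\cG)\leq11F(u'')M(u'',t')\leq1/2.
\]
The last claim follows.
\end{proof}

\paragraph{The witness of a flat jump:}
By (P1) and (P2), a flat jump contains a block of real letters that annihilate each other in the triangle of some $T_{\tilde r}(\tilde c,\tilde v)$. We take
\[
(\tilde r,\tilde c,\tilde v)=\begin{cases}
(n+1,u',c)&\text{if }n\geq\ell/2,\\
(\ell+1,u',u)&\text{if $n<\ell/2$ and $r$ is even},\\
(r,c,u)&\text{if $n<\ell/2$ and $r$ is odd}.
\end{cases}
\]
In all three cases, $\tilde c\geq u'/2$ and $\tilde c-\tilde v\geq\delta u'/3$.

A \emph{cell} is an interval $[(1+\delta/10)^i,(1+\delta/10)^{i+1}]$ with $i\in\mathbb Z$. Let $I=[v_I,c_I]$ be the highest cell contained in $[\tilde v,\tilde c]$, and let $D$ be the power of $2$ with $D\leq\tilde r<2D$. Then
\begin{equation}\label{eq:wit}
u'/3\leq v_I<c_I\leq u',\qquad\delta u't'/8\leq\ell/4\leq D\leq u't'.
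\end{equation}
The pair $(I,D)$ is the \emph{witness} of the jump. Writing $T_k(I)=T_k(c_I,v_I)$, we define its \emph{weight} by
\[
\cT=\cT(I,D)=\alpha c_I\sum_{D\leq k<2D}T_k(I).
\]

\begin{lemma}\label{lem:light}
For $U'\geq1$ and $\zeta,x>0$,
\[
\PP(\text{the jump is flat},\ u'\leq U',\ \cT\leq\zeta,\ q<x)\leq C_\varepsilon U'^{\,C}\zeta x.
\]
\end{lemma}

\begin{proof}
Up to a null set, $\{v_1>0,q<x\}=\{v_1>0,\tau_y>t\}$ for some $t\geq0$. This event has probability at most $x$. Once the dyadic interval of $t'$ is known, so is $\max(u,u_*)$ up to a factor $2$. By~\eqref{eq:nogain} and~\eqref{eq:wit}, there are then at most $C_\varepsilon U'$ possible witnesses. Below, we sum only over those of weight at most $\zeta$. Note that $F(u)/u\leq2\alpha$ for a flat jump.

For $n\geq\ell/2$, summing~\eqref{eq:cond} gives a conditional probability at most $C_\varepsilon U'^{\,C}\zeta$, as required.

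For $n<\ell/2$, note that $t'\geq s_0=\max(t,y/U')$. Split $(s_0,\infty)$ at the powers of $2$, and consider the piece with left end $s$. Put $g=\varphi(y/s,s)$. If $t'$ lies in this piece, then $v_1<y/s$ and $\varphi(u,t')\leq g$. So, by~\eqref{eq:nogain},
\[
\bar H\leq4G\leq g_I,\qquad\text{where }g_I=CU'^{\,C}\alpha c_Ig.
\]
If $r$ is even, Lemma~\ref{lem:dens} bounds the probability of given values of $I$ and $\ell$ by $2F(y/s)T_{\ell+1}(I)g_I$.

If $r$ is odd, then, by (P3), the probability of given values of $I$ and $r$ is at most
\[
F(y/s)\,T_r(I)\int\theta\big(c,(y+r)/c\big)\,\nu(\di c).
\]
Here the integral runs over the $c>0$ with $h(c,(y+r)/c)\leq g_I$, because $h(c,t')\leq G$. If $c_1$ is such a value, then, by~\eqref{eq:key},
\[
\int_0^{c_1}\theta\Big(c,\frac{y+r}c\Big)\nu(\di c)\leq\int_0^{c_1}\theta\Big(c,\frac{y+r}{c_1}\Big)\nu(\di c)\leq h\Big(c_1,\frac{y+r}{c_1}\Big)\leq g_I.
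\]
So the whole integral is at most $g_I$.

The piece therefore contributes at most $C_\varepsilon U'^{\,C}\zeta F(y/s)g=C_\varepsilon U'^{\,C}\zeta\,h(y/s,s)$. By~\eqref{eq:decay}, the sum of $h(y/s,s)$ over the pieces is at most $CU'x$.
\end{proof}

\paragraph{Exceptional and heavy jumps:}
In the slow case, put $U=1$. In the fast case, write $\hat V$ for the quantities $V$ of the slow case. By Theorem~\ref{thm:V} for that case, there are $\hat a,\beta>0$ with
\[
\sum_kk^\beta\hat V_k^{\hat a}<\infty\qquad\text{and}\qquad\hat a\sum_k\hat V_k^{\hat a}\leq1/2.
\]
We put $U=3/\hat a$. A velocity $c\geq U/3$ corresponds to a bullet of speed at most $\hat a$, so
\begin{equation}\label{eq:mirror}
T_k(c,v)\leq\hat V^{\hat a}_k\quad\text{and}\quad\nu(c,\infty)\leq\hat a\qquad(c\geq U/3).
\end{equation}

Fix $\zeta\in(0,1)$. A flat jump is \emph{heavy} if $u'\leq U$ and $\cT>\zeta$, and \emph{exceptional} otherwise.

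\begin{lemma}\label{lem:exc}
Let $\zeta'\in(0,1)$. If $\zeta$ is small enough and $y_0$ is large enough, depending on $\varepsilon$ and $\zeta'$, then, for all $x>0$,
\[
\PP(\text{exceptional},\ Y>x^\gamma)\leq\zeta'y/x\qquad\text{and}\qquad\PP(Y>x^\gamma)\leq Cy/x.
\]
\end{lemma}

\begin{proof}
All other jumps have $Q\leq C$, by Lemma~\ref{lem:nonflat} and~\eqref{eq:Q}. So the second bound follows from the first and the law of $q$.

If $u'\leq U'$ and $Y>x^\gamma$, then $q<CU'^{\,3}y/x$ by~\eqref{eq:Q}. By Lemma~\ref{lem:light}, the exceptional jumps with $u'\leq U$ thus contribute at most $C_\varepsilon\zeta y/x$. It remains to treat $u'>U$, which occurs only in the fast case. Let $\beta'>0$ be a small absolute constant.

Suppose first that $U<u'\leq\ell^{\beta'}$, and that $u'\in(U'/2,U']$ with $U'$ a power of $2$. Then $\ell\geq\max(\delta y,(U'/2)^{1/\beta'})$. By~\eqref{eq:wit} and~\eqref{eq:mirror},
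\[
\cT\leq CU'\ell^{-\beta}\leq C_\varepsilon U'^{\,1-\beta/(2\beta')}y_0^{-\beta/2}.
\]
Apply Lemma~\ref{lem:light} and sum over $U'$. If $\beta'$ is small enough, the result is at most $C_\varepsilon y_0^{-\beta/2}y/x$.

Suppose now that $u'>\max(U,\ell^{\beta'})$. Let $k=\lceil6/\beta'\rceil$ and $s=2k\ell^{-\beta'}$. As $\ell\geq\delta y_0$, we may assume that $\ell\geq2k$ and $s<1$. By concavity, the leftmost particle of the cluster has moved by at least $2k$ at time $\min(s,t')$.

Call a letter \emph{lazy} if its velocity is at most $1/(2s)$. A lazy letter among the last $k$ real letters of the cluster must have been annihilated by that time. All velocities exceed $-1/2$, so a lazy letter cannot catch a real letter on its right by time $s$. Its partner is therefore on its left, and is not lazy. So at least half of these $k$ letters are not lazy. For a given $\ell$, this has probability at most $2^k(2s)^{k/2}\leq C\ell^{-3}$.

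By the first touch remark and~\eqref{eq:mirror}, $\theta(c,t')\geq1/2$ for $c\geq U/3$. So $G\geq h(U,t')\geq1/C$ by~\eqref{eq:key}. As $\lambda\leq1+\ell$, we get $Y\leq(C_\varepsilon\ell^2)^\gamma$. These jumps thus contribute at most $C_\varepsilon/x\leq C_\varepsilon y_0^{-1}y/x$.
\end{proof}

Consider a step $(d,K)$ of a lineage whose final offset is at most $N$, made from the offset $y$. Call it \emph{penalised} if $d=0$, if $K$ makes a heavy jump from $y$, and if $y<L$ or $u'>\delta$.

\begin{lemma}\label{lem:budget}
Let $\zeta$ depend only on $\varepsilon$. If $L=1$, such a lineage has at most $C_\varepsilon$ penalised steps. Under the hypotheses of Theorem~\ref{thm:lin}(ii), it has at most $C_\varepsilon\log(1/(b-a))$ of them.
\end{lemma}

\begin{proof}
Let $(I,D)$ be the witness of a heavy jump. By~\eqref{eq:nogain} and $h(u',t')\leq G$, we have $\varphi(u')\leq C\varphi(u)$.

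Let $x$ be in the middle third of $I$, and let $k\leq\delta D/100$. Then $x+k/t'\leq c_I$ by~\eqref{eq:wit}. So $T_k(x+k/t',v)\geq T_k(I)$ for $v\in[v_I,x]$. Moreover $z^k\geq1/4$ since $k\leq N$, and $f\geq\alpha/C$ and $F\leq2\alpha c_I$ on $I$. As $I\subset[u,u']$, inequality~\eqref{eq:gain} gives
\[
\alpha c_I\sum_{k\leq\delta D/100}T_k(I)\leq C\delta^{-2}.
\]
Every heavy witness has weight more than $\zeta$. Applying this bound to the largest one, we see that a given cell belongs to at most $C_\varepsilon$ heavy witnesses.

A step with witness $(I,D)$ has $y'\geq(1+\delta)y$ and $D\leq y'-1\leq8D/\delta$. The offsets increase, so a witness serves at most $C_\varepsilon$ steps of a lineage. It remains to count cells.

If $\delta<u'\leq U$, there are at most $C_\varepsilon$ possible cells. This settles the case $L=1$. At most one step has $y<L<D$, since it has $y'>L$. Finally, if $D\leq L$ and $v_I\leq b-a$, then~\eqref{eq:TV} gives $\cT\leq2b\|V^b\|_{0,2L}$. This is at most $\zeta$ when the constant of Theorem~\ref{thm:lin} is large enough. So the heavy witnesses with $D\leq L$ have $I\subset[b-a,U]$, which leaves at most $C_\varepsilon\log(1/(b-a))$ cells.
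\end{proof}

\paragraph{The supermartingale:}
Put
\[
m(y,t)=\min\big(L,\max(y,u_*(t)t)\big),\qquad\Psi(y,t)=y^\gamma H^*(y,t)^{1-\gamma}m(y,t)^\eta,
\]
with $m(y,0)=\min(L,y)$. Multiply the weight of each step by $z^\ell$, and also by $\zeta$ if it is penalised. We call the result its \emph{modified weight}.

\begin{lemma}\label{lem:step}
Let $\zeta$, $1/y_0$, $\kappa$ and $a\|V^a\|_{0,R}$ be small enough, depending on $\varepsilon$. Suppose that $L=1$ or $\varepsilon=\eta/100$. Consider the steps that can follow an offset $y\geq y_0$ and a time $t$, and that lead to an offset $y'\leq N$. The integral of $\Psi(y',t')$ against their modified weight is at most $(1-\varepsilon)\Psi(y,t)$.
\end{lemma}

\begin{proof}
Write $H_0=H(y'-1,t')$ and $H_1=H^*(y',t')$, so that $\bar H=(H_0+H_1)/2$. The weighted inequality of arithmetic and geometric means gives
\[
H_0^\gamma H_1^{1-\gamma}\leq2\gamma^\gamma(1-\gamma)^{1-\gamma}\bar H\leq(1+3\varepsilon^2)\bar H.
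\]
Also $(\bar H/4)^\gamma H_1^{1-\gamma}\leq\bar H$, since $H_1\leq2\bar H$. Hence $H_1^{1-\gamma}/\bar H\leq(1+3\varepsilon^2)G^{-\gamma}$.

For $d\geq0$, take the $2^dy$-cluster of the random word. If it gives one of the steps considered, put
\[
Z_d=\Big(\frac{y'}G\Big)^\gamma\Big(\frac{m(y',t')}{m(y,t)}\Big)^\eta,
\]
multiplied by $\zeta$ if the step is penalised. Otherwise put $Z_d=0$. So $Z_d$ vanishes outside $\{\tau_y>t\}$, an event of probability $p=H(y,t)\leq H^*(y,t)$. Of the two choices of the first colour, one makes the cluster even and the other makes it odd. By Lemma~\ref{lem:dens}, the integral in the statement is at most
\[
\frac{1+\kappa}2\,(1+3\varepsilon^2)\,m(y,t)^\eta\sum_{d\geq0}\kappa^d\,\EE Z_d.
\]
It therefore suffices to prove that
\begin{equation}\label{eq:goal}
\sum_{d\geq0}\kappa^d\,\EE Z_d\leq(2-3\varepsilon)\,y^\gamma p^{1-\gamma}.
\end{equation}

Put $\bar t=\max(t,2y)$ and $\Gamma=m(y,t')/m(y,t)$. As $u_*$ is nonincreasing and at most $1/2$, we have $\Gamma\leq\max(1,t'/\bar t)$ when $t'>t$. For a jump from $y$ with $t'>t$, inequality~\eqref{eq:decay} and $y\geq1/\delta$ give
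\begin{equation}\label{eq:Z}
q\leq p,\qquad\Gamma\leq2p/q,\qquad Z_0\leq(1+\delta)\,Y\,\Gamma^\eta.
\end{equation}

\emph{Ordinary jumps.} Call a jump from $y$ ordinary if it is neither exceptional nor penalised. We claim that, on $\{v_1>0,\ t'>t\}$,
\begin{equation}\label{eq:ord}
\EE[Z_0;\ \text{ordinary}\mid\cG]\leq(1+\delta)^3(y/q)^\gamma\max(1,0.98\,\Gamma^\eta).
\end{equation}
If $y<L$ or $u_*>\delta$, no ordinary jump is flat. Then~\eqref{eq:ord} follows from Lemma~\ref{lem:nonflat}, because $\Gamma\leq1+\delta$ when $u\geq u_*/(1+\delta)$.

If $y\geq L$ and $u_*\leq\delta$, then $m=L$ before and after the jump. So $Z_0\leq(1+\delta)(y/q)^\gamma Q\lambda^{-\eta}$. Every ordinary jump has $Q\leq1+\delta$ or $u'\leq\delta$, and in both cases $Q\lambda^{-\eta}\leq1+\delta$. This proves~\eqref{eq:ord}.

We now integrate over $q$. By~\eqref{eq:Z},
\begin{equation}\label{eq:mainterm}
\EE[Z_0;\ \text{ordinary}]\leq(1+\delta)^3\Big(\frac1{1-\gamma}+8\cdot0.98^{1/(3\eta)}\,\mathbf 1\{L>1\}\Big)y^\gamma p^{1-\gamma}.
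\end{equation}
Indeed, the maximum in~\eqref{eq:ord} equals $1$ unless $L>1$ and $q\leq2p\cdot0.98^{1/\eta}$. We choose $\eta$ so small that $8\cdot0.98^{1/(3\eta)}\leq10^{-4}\eta$. As $1/(1-\gamma)=2/(1+2\varepsilon)$, the right-hand side is then at most $(2-3.4\varepsilon)y^\gamma p^{1-\gamma}$.

\emph{An elementary bound.} Let $W\geq0$ vanish outside an event of probability at most $p$. Suppose that $\PP(W>x^\gamma)\leq B/x$ and $\PP(W>0,\Gamma'>x)\leq4p/x$ for all $x>0$. H\"older's inequality gives
\begin{equation}\label{eq:holder}
\EE[W\Gamma'^{\,\eta}]\leq\Big(\int_0^p(B/s)^{3\gamma/2}\di s\Big)^{2/3}\Big(\int_0^p(4p/s)^{3\eta}\di s\Big)^{1/3}\leq CB^\gamma p^{1-\gamma}.
\end{equation}

\emph{Exceptional and penalised jumps.} By~\eqref{eq:Z}, \eqref{eq:holder} and Lemma~\ref{lem:exc}, they contribute at most $C(\zeta'^{\,\gamma}+\zeta)y^\gamma p^{1-\gamma}$ to $\EE Z_0$.

\emph{Steps with $d\geq1$ or $v_1<0$.} Let $k\geq0$ be the number of roots of the front that have negative velocity. Let $\tilde w$ be the suffix that starts with $i_{k+1}$, and put $\tilde y=2^dy+r_1+\dots+r_k$. By~\eqref{eq:short}, $\tilde y\leq2^{d+k}y$. By (P3), $\tilde w$ makes a jump from $\tilde y$ with the same $y'$ and $t'$. Let $\tilde Y$ be the value of $Y$ for this jump. By convexity, $t'\leq2^{d+k}\tau_y(\tilde w)$. Hence
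\[
Z_d\leq2\cdot4^{d+k}\,\tilde Y\,\Gamma'^{\,\eta},\qquad\text{where }\Gamma'=\max\big(1,\tau_y(\tilde w)/\bar t\,\big).
\]
Fix $k$ and $r_1,\dots,r_k<R$. By~\eqref{eq:TV} and independence, the law of $\tilde w$ restricted to this event is at most $\prod_i(aV^a_{r_i})$ times the law of the random word, up to its irrelevant first colour.

Write $\omega=a\|V^a\|_{0,R}$. By~\eqref{eq:decay}, for $x\geq1$, the event $\Gamma'>x$ has probability at most $\sum_k\omega^k\,2p/x\leq4p/x$. By Lemma~\ref{lem:exc}, we can thus apply~\eqref{eq:holder} with $B=y\sum_k\omega^kC^{d+k+1}$. The sum starts at $k=1$ when $d=0$, and at $k=0$ otherwise. So these steps contribute at most $C(\omega^\gamma+\kappa)y^\gamma p^{1-\gamma}$ to the left-hand side of~\eqref{eq:goal}.

Choose first $\zeta'$, then $\zeta$ and $y_0$, and then $\kappa$ and the bound on $\omega$, so that the last two contributions add up to at most $0.4\,\varepsilon\,y^\gamma p^{1-\gamma}$. This proves~\eqref{eq:goal}.
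\end{proof}

\paragraph{End of the proof:}
Iterate Lemma~\ref{lem:step} and sum over the number of steps. The integral of the final value of $\Psi$, against the modified weight of the lineages with final offset at most $N$, is at most $\Psi(y_0,0)/\varepsilon\leq y_0/\varepsilon$.

For these lineages, the product of the factors $z^\ell$ is at least $z^N\geq1/4$. If the final offset exceeds $N/2$, then $H^*\geq1/N$ gives
\[
\Psi\geq\tfrac12N^{-2\varepsilon}\min(N,L)^\eta.
\]
Hence $\Omega(N)\leq C_\varepsilon\zeta^{-P}N^{2\varepsilon}\min(N,L)^{-\eta}$, where $P$ is the largest possible number of penalised steps. Lemma~\ref{lem:budget} now gives both parts of Theorem~\ref{thm:lin}.\qed

\begin{thebibliography}{DKJ+19}

\bibitem[Arr81]{Arr81}
R.~Arratia.
Limiting point processes for rescalings of coalescing and annihilating random walks on $\mathbb Z^d$.
\emph{Ann. Probab.} 9, 1981.

\bibitem[BEK00]{BEK00}
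R.~A. Blythe, M.~R. Evans and Y.~Kafri.
Stochastic ballistic annihilation and coalescence.
\emph{Phys. Rev. Lett.} 85:3750, 2000.

\bibitem[BM20]{BM20}
N.~Broutin and J.-F. Marckert.
The combinatorics of the colliding bullets.
\emph{Random Structures Algorithms} 56, 2020. arXiv:1709.00789.

\bibitem[Cas24]{Cas24}
J.~Casse.
Quasi-reversible bullet models: colliding bullet model with creations and a new(?)\ loop model.
arXiv:2410.00750, 2024.

\bibitem[DKJ+19]{DKJ19}
B.~Dygert, C.~Kinzel, M.~Junge, A.~Raymond, E.~Slivken and J.~Zhu.
The bullet problem with discrete speeds.
\emph{Electron. Commun. Probab.} 24, no.~27, 2019.

\bibitem[HST21]{HST21}
J.~Haslegrave, V.~Sidoravicius and L.~Tournier.
Three-speed ballistic annihilation: phase transition and universality.
\emph{Selecta Math.} 27, 2021.

\bibitem[KW14]{KW14}
M.~Kleber and D.~Wilson.
\emph{Ponder This} challenge, IBM Research, May 2014.

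\bibitem[Mei25]{Mei25}
J.~Meisel.
The critical velocity of the bullet process appears pathwise.
arXiv:2501.14219, 2025.

\bibitem[Pia95]{Pia95}
J.~Piasecki.
Ballistic annihilation in a one-dimensional fluid.
\emph{Phys. Rev. E} 51, 1995.

\bibitem[ST17]{ST17}
V.~Sidoravicius and L.~Tournier.
Note on a one-dimensional system of annihilating particles.
\emph{Electron. Commun. Probab.} 22, 2017. arXiv:1610.05955.

\end{thebibliography}

\end{document}
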